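# Universality of the Hausdorff dimension and of the multifractal spectrum of critical quasiperiodic operators at every irrational frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monotone analytic families of one-frequency $SL(2,\mathbb R)$ cocycles are studied under the assumption that all spectral energies are critical with acceleration one. It is proved, for every irrational frequency, that each portion of the spectrum has exactly the same Hausdorff dimension as the spectrum of Harper's operator. The multifractal spectra of the densities of states also coincide. The result covers the extended Harper model on its critical line, where this universality was predicted by Han, Thouless, Hiramoto and Kohmoto. It also covers the critical unitary almost Mathieu operator with coupling in $(0,1)$ and small square-symmetric analytic perturbations of Harper's operator.

## 1. Introduction

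The subject of this paper is the fractal structure of the spectrum of critical quasiperiodic operators. The basic example acts in $\ell^2(\mathbb Z)$ by

$$
\begin{gathered}
(Hu)_n=c(x+n\alpha)u_{n+1}+\overline{c(x+(n-1)\alpha)}\,u_{n-1}+2\cos 2\pi(x+n\alpha)\,u_n,\\
c(x)=\lambda_1e^{-2\pi i(x+\alpha/2)}+1+\lambda_3e^{2\pi i(x+\alpha/2)}.
\end{gathered}\tag{1.1}
$$

Here $\alpha$ is irrational and $\lambda_1,\lambda_3\ge0$. The operator describes an electron on the square lattice with magnetic flux $\alpha$ and hopping amplitudes $\lambda_1,\lambda_3$ along the diagonals. For $\lambda_1=\lambda_3=0$ it is Harper's operator, that is, the critical almost Mathieu operator. We denote the spectrum of Harper's operator by $\Sigma_\alpha$.

From numerical and heuristic work, Han, Thouless, Hiramoto and Kohmoto [1] concluded that the multifractal structure of the spectrum of (1.1) does not change as long as the nearest-neighbour terms dominate. This is an instance of a general universality conjecture for the Hofstadter spectrum. Koch and Kocić [2] and Koch [3] studied that conjecture by renormalization, mainly at the golden mean.

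The rigorous results on the dimension known to us are inequalities. Becker, Jitomirskaya and Krasovsky [5], extending a theorem of Last [4], proved that $\dim\Sigma_\alpha\le1/2$ for all irrational $\alpha$. In [6] they obtained the same bound for (1.1). Avila, Last, Shamis and Zhou [7] showed that $\dim\Sigma_\alpha=0$ if

$$\beta(\alpha):=\limsup_{q\to\infty}\frac{-\ln\operatorname{dist}(q\alpha,\mathbb Z)}{q}>0 .$$

Helffer, Liu, Qu and Zhou [8] proved that $\dim\Sigma_\alpha>0$ for a dense set of frequencies, and Qu and Wang [9] obtained a uniform positive lower bound for almost every $\alpha$. Such estimates cannot show that two operators have the same positive dimension.

Our aim is to prove this equality for every irrational $\alpha$, together with the equality of the multifractal spectra. We do so for a class $\mathcal G$ which contains (1.1) whenever $\lambda_1+\lambda_3<1$. In particular, the bounds of [5, 7, 8, 9] hold for the whole class.

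Renormalization is not used. When $\beta(\alpha)=0$, we reduce the given equation to a two-parameter model equation by Birkhoff's gluing method [12]. A family of this kind appears in the work of Buslaev and Fedotov [13] on Harper's equation. We then show that the maxima of the Lyapunov exponent in the gaps of the model interlace with those of Harper's operator. The idea of following a gap by excluding critical points of the Lyapunov exponent is due to Riedel [14]. For the persistence of gaps at critical coupling and for the monotonicity of their heights in the coupling, see Borgnia and Faust [15] and Cavicchioli [16]. The maxima are the slit heights of a comb domain in the sense of Marchenko and Ostrovskii [17]. The last step shows that interlacing combs produce sets of equal dimension.

Throughout, $\dim$ is the Hausdorff dimension, with $\dim\varnothing=0$. We write
$$\mathbb T=\mathbb R/\mathbb Z,\qquad z=e^{2\pi ix},\qquad \omega=e^{2\pi i\alpha},\qquad \Gamma=\mathbb Z+\alpha\mathbb Z .$$
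The letter $C$ denotes various positive constants, which may depend on the families and on the point under consideration.

## 2. Statement of the results

For an analytic map $A:\mathbb T\to SL(2,\mathbb R)$ put $A^{(n)}(x)=A(x+(n-1)\alpha)\cdots A(x)$ and

$$L(A,\varepsilon)=\lim_{n\to\infty}\frac1n\int_{\mathbb T}\ln\|A^{(n)}(x+i\varepsilon)\|\,dx .$$

Let $A_E$ be a family of such maps, with $E$ in an open interval $I$. We write $L(E,\varepsilon)=L(A_E,\varepsilon)$ and $L(E)=L(E,0)$. The *spectrum* $\Sigma=\Sigma_A$ is the set of $E\in I$ for which the cocycle $(\alpha,A_E)$ is not uniformly hyperbolic.

We say that $A\in\mathcal G$ if the following conditions hold.

1. The map $(E,x)\mapsto A_E(x)$ is real analytic, and each $A_E$ is homotopic to a constant.
2. For some $n\ge1$ we have $\partial_E\arg\bigl(A_E^{(n)}(x)v\bigr)>0$ for all $E$, $x$ and $v\in\mathbb R^2\setminus\{0\}$.
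3. The set $\Sigma$ is nonempty, and for each $E\in\Sigma$ we have $L(E,\varepsilon)=2\pi|\varepsilon|$ for small $\varepsilon$.

Condition (3) says that the spectral energies are critical with acceleration one, in the terminology of [10]. The restriction of $A\in\mathcal G$ to an open subinterval meeting $\Sigma$ again belongs to $\mathcal G$.

The spectra of the following operators are spectra of families in $\mathcal G$. This is verified in §3.

**(a)** The operators (1.1) with $\lambda_1+\lambda_3<1$, including Harper's operator.

**(b)** The critical unitary almost Mathieu operator [20] with couplings $\lambda_1=\lambda_2=\lambda\in(0,1)$. Here $E$ is the argument of the spectral parameter.

**(c)** Let $T$ be the shift in $\ell^2(\mathbb Z)$ and let $Z$ be multiplication by $e^{2\pi i(x+n\alpha)}$. Consider
$$H=T+T^{-1}+Z+Z^{-1}+\sum_{j,k\in\mathbb Z} V_{jk}Z^jT^k,\qquad \sum|V_{jk}|\,100^{|j|+|k|}<\delta_0,\tag{2.1}$$
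where $\delta_0>0$ is a small absolute constant. We require $H$ to be self-adjoint and invariant under the automorphism $Z\mapsto T$, $T\mapsto Z^{-1}$. Perturbations of this type were introduced by Helffer and Sjöstrand [22].

Let $\pi N(E)$ be the mean angle through which $A_E$ turns a vector, for a continuous choice of lift. In examples (a) and (c), $N$ is the integrated density of states. In (b) the same holds up to normalization.

As shown in §4, $N$ is continuous and nondecreasing, $\operatorname{supp}dN=\Sigma$, and $N$ takes values in $\Gamma$ on the gaps. Let $J_A$ be the interior of $N(I)$. Every $\xi\in J_A\setminus\Gamma$ equals $N(E)$ for exactly one energy $E=E_A(\xi)$, and these energies exhaust $\Sigma$ up to a countable set.

The scaling exponent and the multifractal spectrum are defined by

$$a_A(E)=\liminf_{r\to0}\frac{\ln\bigl(N(E+r)-N(E-r)\bigr)}{\ln r},\qquad f_A(t)=\dim\{E\in\Sigma_A:\ a_A(E)=t\}.$$

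Let $f_\alpha$ denote the function $f_A$ for Harper's operator.

**Theorem.** *Let $\alpha$ be any irrational number, and let $A,A'\in\mathcal G$.*

1. *We have*
$$\dim\Sigma_A=\dim\Sigma_\alpha,\qquad f_A\equiv f_\alpha .$$
*Moreover, $a_A$ is equal $dN$-almost everywhere to a constant depending only on $\alpha$.*

2. *Let $\gamma\in\Gamma$ and $Y=\bigl(J_A\cap(J_{A'}-\gamma)\bigr)\setminus\Gamma$. Then*
$$\dim E_A(X)=\dim E_{A'}(X+\gamma)\quad\text{for every }X\subset Y,$$
*and $a_A(E_A(\xi))=a_{A'}(E_{A'}(\xi+\gamma))$ for all $\xi\in Y$ outside a set of dimension zero.*

Since $I$ may be shrunk, the theorem also says that all portions of $\Sigma_\alpha$ itself have the same dimension and the same multifractal spectrum.

The proof rests on a comparison of gaps. For $\gamma\in\Gamma\cap J_A$ define the *height*

$$\ell_A(\gamma)=\max\{L(E):\ N(E)=\gamma\}.$$

For $k\ge1$ let $h_k$ be the height for Harper's operator at the fractional part of $k\alpha$. By the symmetry $E\mapsto-E$, it is also the height at the fractional part of $-k\alpha$.

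**Lemma on gaps.**

1. *For every irrational $\alpha$ we have $h_1\ge h_2\ge\cdots$ and $h_k\to0$.*

2. *Let $\beta(\alpha)=0$ and $A\in\mathcal G$. Every point of $\Sigma_A$ outside a countable set lies in an open interval $I_1\subset I$ with the following property. There is an integer $m\ge1$ such that*
$$h_{|k|+m}\le\ell_A(k\alpha+l)\le h_{|k|-m}\tag{2.2}$$
*whenever $k,l\in\mathbb Z$, $|k|>m$, and $k\alpha+l$ is interior to $N(I_1)$.*

## 3. The results of Avila and Hamilton

This section collects the known facts that we need and shows that examples (a)–(c) belong to $\mathcal G$.

### 3.1. Cocycles

The following is proved in [10]. The function $L(A,\varepsilon)$ is convex and piecewise linear in $\varepsilon$, with slopes in $2\pi\mathbb Z$. It is even when $A$ is real. If $L(A,\varepsilon_0)>0$, then $A(\cdot+i\varepsilon_0)$ is uniformly hyperbolic if and only if $L(A,\cdot)$ is affine near $\varepsilon_0$. Uniform hyperbolicity is an open condition in $(\alpha,A)$. The invariant directions are holomorphic in $x$ and in holomorphic parameters, and smooth in $\alpha$.

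We also use the standard properties of the rotation number [23]. For real cocycles homotopic to a constant, $N$ is continuous in $A$. The *label* of a uniformly hyperbolic cocycle is the degree $k$ of its unstable direction $\mathbb T\to\mathbb R/\pi\mathbb Z$, and it satisfies $N\in k\alpha+\mathbb Z$. A real conjugation
$$A(x)\mapsto B(x+\alpha)^{-1}A(x)B(x),\qquad B(x+1)=\pm B(x),$$
with constant $\det B\neq0$, preserves $L$ and replaces $N$ by $\pm N+\gamma_0$ with $\gamma_0\in\Gamma$.

Two consequences will be used repeatedly.

**Criticality test.** *Suppose that near $\varepsilon=0$ the function $L(A,\varepsilon)$ coincides with a convex function $\tilde L$. Suppose that the line $2\pi\varepsilon$ supports $\tilde L$ at some $\varepsilon_0>0$, or is its asymptote at $+\infty$. Then either $A$ is uniformly hyperbolic, or $L(A,\varepsilon)=2\pi|\varepsilon|$ for small $\varepsilon$.*

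Indeed, $\tilde L\ge2\pi\varepsilon$, and the right slope at $0$ is $0$ or $2\pi$. In the first case $L$ is a positive constant near $0$. In the second case convexity forces $\tilde L=2\pi\varepsilon$ for small $\varepsilon\ge0$.

**Diagonal form at a complex phase.** Let $A_E$ be an analytic family with $L(E_0,\varepsilon)=2\pi|\varepsilon|$ for small $\varepsilon$. Fix a small $\varepsilon_0>0$. The cocycle is uniformly hyperbolic for $E$ in a disc $W\ni E_0$ and $z$ in a thin annulus $\Pi$ around the circle $|z|=e^{-2\pi\varepsilon_0}$. Holomorphic line bundles on $W\times\Pi$ are trivial. Hence there are holomorphic maps $F:W\times\Pi\to SL(2,\mathbb C)$ and $\psi:W\times\Pi\to\mathbb C$ such that

$$F(\omega z)^{-1}A_E\,F(z)=\operatorname{diag}\bigl(z^{-1}e^{\psi},\,ze^{-\psi}\bigr).\tag{3.1}$$

The power $z^{-1}$ is determined by the slope $2\pi$. If $\chi(E)$ is the constant term of the Laurent series of $\psi$, then

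$$L(E,\varepsilon)=2\pi\varepsilon+\operatorname{Re}\chi(E)\quad\text{for $\varepsilon$ near }\varepsilon_0.\tag{3.2}$$

### 3.2. Conformal and quasiconformal maps

Let $\mathbb D$ be the unit disc.

**Hamilton's theorem** [11]. *Let $g:\mathbb D\to\mathbb D$ be univalent and let $X\subset\partial\mathbb D$. The set of points of $\partial\mathbb D$ at which $g$ has a radial limit belonging to $X$ has dimension at most $\dim X$.*

We also need two classical facts [25]. By Mori's theorem, a $K$-quasiconformal homeomorphism of $\mathbb D$ and its inverse are Hölder continuous on $\overline{\mathbb D}$ with exponent $1/K$. By the Koebe and Beurling estimates, for every univalent $g:\mathbb D\to\mathbb C$ and every curve $\Lambda\subset\mathbb D$,

$$|g'(0)|\,(\operatorname{diam}\Lambda)^2\le C\operatorname{diam}g(\Lambda),\tag{3.3}$$

with an absolute constant $C$.

We apply these facts to half-discs. This is legitimate because the Riemann map of a half-disc extends conformally across the open diameter.

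### 3.3. The examples

For Jacobi and CMV matrices, the spectrum is the set of energies without uniform hyperbolicity [24]. Criticality in (a) and (b) is known [19, 20], and we include the short verification.

**(a)** Put $b=|c|>0$ and $w=2\cos2\pi x-E$. After a diagonal gauge transformation the transfer matrix is

$$A_E=\frac1b\begin{pmatrix}w&-1\\ b^2&0\end{pmatrix}.\tag{3.4}$$

Conditions (1) and (2) hold, with $n=2$. Let $\tilde c$ be the analytic continuation of $\bar c$. Near the real axis, $bA_E$ is conjugate to the trigonometric polynomial
$$\begin{pmatrix}w(x)&-\tilde c(x-\alpha)\\ c(x)&0\end{pmatrix}.$$
Its coefficient of $z^{-1}$ has the dominant eigenvalue $\varrho=\frac12\bigl(1+\sqrt{1-4\lambda_1\lambda_3}\bigr)$. Its Lyapunov exponent is therefore $2\pi\varepsilon+\ln\varrho+o(1)$ as $\varepsilon\to+\infty$. Jensen's formula gives $\int\ln b=\ln\varrho$, so the criticality test applies.

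**(b)** The operator is equivalent to the extended CMV matrix whose Verblunsky coefficients are alternately $\lambda\sin2\pi(x+n\alpha)$ and $\lambda'=\sqrt{1-\lambda^2}$ [21]. Its cocycle, with values in $SU(1,1)\cong SL(2,\mathbb R)$, is

$$\frac{S(\lambda')\,S(\lambda\sin2\pi x)}{\lambda\sqrt{1-\lambda^2\sin^22\pi x}},\qquad S(t)=\begin{pmatrix}1&-t\\-t&1\end{pmatrix}\begin{pmatrix}e^{iE/2}&0\\0&e^{-iE/2}\end{pmatrix}.$$

With the appropriate orientation, conditions (1) and (2) hold with $n=1$. The coefficient of $z^{-1}$ in the numerator has eigenvalues of moduli $\lambda(1\pm\lambda')/2$. The geometric mean of the denominator is $\lambda(1+\lambda')/2$. The test applies again.

**(c)** We work in the Banach algebra with the norm
$$\Bigl\|\sum Y_{jk}Z^jT^k\Bigr\|=\sum|Y_{jk}|\,10^{|j|}100^{|k|}.$$
For complex $E$ with $|E|\le5$ we look for a factorization

$$H-E=(1+X_-)\,\mathcal J\,(1+X_+),\qquad \mathcal J=cT+T^{-1}\tilde c+w.$$

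Here $c,\tilde c,w$ are functions of $Z$, and $X_+$ and $X_-$ contain only positive and only negative powers of $T$, respectively.

For $V=0$ we have $X_\pm=0$ and $\mathcal J=\mathcal J_0=T+T^{-1}+w_0$, with $\|w_0\|\le25$. The linearization at this solution is $X_-\mathcal J_0+\delta \mathcal J+\mathcal J_0X_+$. Its part containing the powers $T^k$ with $k\ge2$ equals $TX_+$ up to an error of norm at most $26\|X_+\|$, whereas $\|TX_+\|=100\|X_+\|$. The powers $k\le-2$ are treated in the same way. Thus the linearization is invertible, uniformly in $\alpha$ and $E$.

The inverse function theorem gives a unique solution within $O(\delta_0)$ of the unperturbed one, and this solution is holomorphic in $E$. For real $E$, uniqueness gives $X_-=X_+^*$ and $\mathcal J=\mathcal J^*$. The spectrum of $H$ is therefore the spectrum of the family (3.4) with $b^2=c\tilde c$ and $|E|<4.5$. This family is close to Harper's, so conditions (1) and (2) hold.

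To check (3), let $\mathcal D(s,t)$ be the logarithm of the Fuglede–Kadison determinant [27] of $H-E$ after the substitution $Z\mapsto sZ$, $T\mapsto tT$. The determinant is taken with respect to the canonical trace $\tau$ of the rotation algebra. It is multiplicative. If $\|X\|<1$ and $X$ contains only positive or only negative powers of $T$, the determinant of $1+X$ is $1$, because $\tau(\ln(1+X))=0$. Hence $\mathcal D$ can be computed from $\mathcal J$.

Let $9\le t\le10$. For $\mathcal D(1,t)$ we factor out the dominant term $tcT$, and obtain
$$\mathcal D(1,t)=\ln t+\int\ln b\,dx .$$
On the circle $|z|=t$ we have $|w|>3.8$. The equation $d(x)=w(x)-b^2(x-\alpha)/d(x-\alpha)$ thus has a continuous solution there with $|d|>3$, and
$$\mathcal J=(1+T^{-1}\tilde c\,d^{-1})\,d\,(1+d^{-1}cT).$$
The function $d/b$ is the unstable multiplier of (3.4), and $b$ has winding number zero. Hence
$$\mathcal D(t,1)=L\Bigl(E,\frac{\ln t}{2\pi}\Bigr)+\int\ln b\,dx .$$
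The symmetry of $H$ gives $\mathcal D(t,1)=\mathcal D(1,t)$. So $L(E,\varepsilon)=2\pi\varepsilon$ on an interval, and the test applies.

Finally, outside the spectrum, $H-E$ and $\mathcal J$ are joined by the path of invertible self-adjoint operators $(1+tX_+)^*\mathcal J(1+tX_+)$, $0\le t\le1$. So $N$ equals the integrated density of states of $H$ on the gaps. The gaps are dense by the theorem and [5], and therefore the two functions agree everywhere. This identification is not used in the proofs.

## 4. The conformal map associated with the spectrum

Let $A\in\mathcal G$. We first construct the complex rotation number, as in [18].

Use the coordinates $(v_1-iv_2,\,v_1+iv_2)$ in $\mathbb C^2$. Real directions then correspond to vectors $(1,\zeta)$ with $|\zeta|=1$. Write
$$A_E^{(n)}(x)\binom1\zeta=\mu(x,\zeta)\binom1{\zeta'} .$$
By condition (2), for small $\eta=\operatorname{Im}E>0$ the map $\zeta\mapsto\zeta'$ sends $\overline{\mathbb D}$ into the disc of radius $1-\eta/C$. This remains true for all frequencies $\alpha'$ close to $\alpha$. Hence the cocycle is uniformly hyperbolic, with an unstable direction $\zeta(x)\in\mathbb D$. The function

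$$\Theta_{\alpha'}(E)=\frac{i}{\pi n}\int_{\mathbb T}\ln\mu(x,\zeta(x))\,dx$$

is holomorphic in $E$. The branch of the logarithm is fixed by the lift used to define $N$.

The direction $\zeta(x)$ is the limit of the images of $0$ under products of Möbius maps. Each factor contracts the hyperbolic metric by $1-\eta/C$. A change of frequency moves the output of the $j$th factor by at most $Cj\eta^{-1}|\alpha-\alpha'|$ in this metric. Summing over $j$ gives

$$|\Theta_\alpha(E)-\Theta_{\alpha'}(E)|\le C\eta^{-3}|\alpha-\alpha'|.\tag{4.1}$$

Put $\Theta=\Theta_\alpha$, so that $\operatorname{Im}\Theta=L/\pi$. The function $L$ is nonnegative and upper semicontinuous, vanishes on $\Sigma$, and is continuous off $\Sigma$. Hence it is continuous.

The multiplier of $A_E^{(jn)}$ is an affine function of $\zeta$ without zeros in $\overline{\mathbb D}$, so its argument varies there by less than $\pi$. Consequently the finite averages defining $\operatorname{Re}\Theta$ converge uniformly for $\eta\ge0$. Thus $\Theta$ is continuous up to $I$, and

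$$\Theta=N+iL/\pi\quad\text{on }I .$$

The function $L$ is subharmonic, harmonic off $\Sigma$, and symmetric about the real axis. By the Cauchy–Riemann equations its Riesz measure is $dN$. So locally

$$L(E)=\int\ln|E-t|\,dN(t)+(\text{a harmonic function even in }\operatorname{Im}E),\tag{4.2}$$

where the integral is over a compact subinterval of $I$. The minimum principle gives $\operatorname{supp}dN=\Sigma$. In particular $\Sigma$ has no isolated points. This proves the properties of $N$ stated in §2.

For $E\in\Sigma$, Harnack's inequality and (4.2) give

$$\frac\eta C\le L(E+i\eta)=\frac12\int\ln\Bigl(1+\frac{\eta^2}{(t-E)^2}\Bigr)dN(t)+O(\eta^2).\tag{4.3}$$

It follows that $a_A(E)\le1$ and that $\int(t-E)^{-2}dN(t)=\infty$. Moreover, for $0<\kappa<1$ the three estimates

$$N(E+r)-N(E-r)=O(r^\kappa),\qquad \Theta'(E+ir)=O(r^{\kappa-1}),\qquad \Theta(E+ir)-\Theta(E)=O(r^\kappa)\tag{4.4}$$

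are equivalent. The first implies the second by differentiating (4.2). The second implies the third by integration. The third implies the first by (4.3).

We call the segments $[\gamma,\ \gamma+i\ell_A(\gamma)/\pi]$, $\gamma\in\Gamma\cap J_A$, the *slits* of $A$.

**Lemma 1.** *Let $\xi_0\in J_A\setminus\Gamma$, and let $U$ be a sufficiently small upper half-disc centred at $E_A(\xi_0)$. Then $\Theta$ is univalent in $U$. There are arbitrarily small rectangles $\mathcal R=(\xi_0-r,\xi_0+r)\times(0,r')$ such that $\Theta(U)\cap \mathcal R$ is $\mathcal R$ with the slits removed. Furthermore,*

$$\dim E_A(X)\le\dim X\quad\text{for all }X\subset J_A\setminus\Gamma.\tag{4.5}$$

*Proof.* By (4.2),
$$\pi\operatorname{Re}\Theta'(E)=\operatorname{Im}E\,\Bigl(\int|E-t|^{-2}dN(t)+O(1)\Bigr).$$
By Fatou's lemma the integral tends to infinity as $E\to E_A(\xi_0)$. So $\operatorname{Re}\Theta'>0$ in the convex set $U$, and $\Theta$ is univalent there.

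The only point of $\overline U$ mapped to $\xi_0$ is $E_A(\xi_0)$. Choose $\mathcal R$ disjoint from the image of the semicircle, with base strictly between the values of $N$ at the ends of the diameter. Since $L$ is continuous, we can narrow $\mathcal R$ until all slits standing on its base are shorter than $r'/2$.

The part of $\partial\Theta(U)=\Theta(\partial U)$ inside $\mathcal R$ then consists exactly of the slits. Their complement in $\mathcal R$ is connected and meets $\Theta(U)$, so it lies in $\Theta(U)$.

Inequality (4.5) follows from Hamilton's theorem, applied to the maps $\Theta$ of countably many such half-discs into the upper half-plane. ∎

## 5. Proof of the lemma on gaps

### 5.1. The model equation

Let $\mathcal M$ be the set of real trigonometric polynomials
$$M=M_1z+M_0+\overline{M_1}z^{-1}$$
that are homotopic to a constant and satisfy $\det M\equiv1$ and $\operatorname{tr}M_1=1$. The matrix $M_1$ is then a projection of rank one, so the criticality test applies. Therefore $L$ vanishes at the points of $\mathcal M$ that are not uniformly hyperbolic. As in §4, $L$ is continuous on $\mathcal M$.

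Put $\vartheta=2\pi x$. Let $\mathcal S\subset\mathcal M$ be the surface formed by the matrices

$$M=\frac1{1-s^2}\begin{pmatrix}u+2\cos\vartheta&-v-2s\sin\vartheta\\ v-2s\sin\vartheta&s^2(u-2\cos\vartheta)\end{pmatrix},\qquad |s|<1,\quad s^2u^2+v^2=(1+s^2)^2.\tag{5.1}$$

The line $s=0$, $v=1$ is Harper's family, with $E=-u$. Conjugation by $\sigma=\operatorname{diag}(1,-1)$ sends $(s,u,v)$ to $(-s,u,-v)$ and changes the sign of the label. We have

$$\operatorname{tr}(M_1\overline{M_1})=\Bigl(\frac{1+s^2}{1-s^2}\Bigr)^2,\qquad \operatorname{tr}M_0=\frac{1+s^2}{1-s^2}\,u.\tag{5.2}$$

**Lemma 2.** *Every $M\in\mathcal M$ is conjugate, by a constant real matrix, to a point of $\mathcal S$ with $s>0$, or with $s=0$ and $v=1$. Within each of these two cases the conjugation can be chosen locally continuous in $M$.*

*Proof.* Suppose first that the range of $M_1$ is a real line, which we take as the first axis. The second row of $M$ is then a nonzero real constant $(c_1,c_2)$, and the first row of $M_1$ is $(1,p)$. The coefficient of $z$ in $\det M$ gives $c_2=pc_1$, so $p$ is real. We may therefore assume that $M_1=\operatorname{diag}(1,0)$. Then $c_2=0$, and a diagonal conjugation gives (5.1) with $s=0$ and $v=1$.

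Suppose now that the range is not real. After a real conjugation we may assume that it is the point $\zeta=0$ in the coordinates of §4. In these coordinates $M$ lies in $SU(1,1)$ and has first row $(z+p_0,\ pz+p_1)$. The condition $\det M\equiv1$ means that
$$\bar p_0=p\bar p_1,\qquad |p|^2|p_1|^2=|p|^2+|p_1|^2 .$$
If $p=p_1=0$, then $M$ is a rotation of degree $\pm1$, which is excluded. Otherwise $|p|>1$, and the kernel of $M_1$ is the point $\zeta=-1/p\in\mathbb D$.

Thus the range and the kernel are distinct points of the same hyperbolic plane. A real conjugation, locally continuous in $M$, takes them to the directions $(1,is)$ and $(1,i/s)$ with $0<s<1$. This determines $M_1$ as in (5.1). The coefficient of $z$ in $\det M$ gives the form of $M_0$, and the constant term gives the relation between $s$, $u$ and $v$. ∎

For $0<s<1$ define $\phi\in\mathbb R$ by $su+iv=(1+s^2)e^{i\phi}$. Let $R_\phi$ be the rotation through $\phi$, and put
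$$D_s=\operatorname{diag}(s^{-1/2},s^{1/2}),\qquad s'=\frac{1-s}{1+s}.$$
Multiplying out shows that (5.1) equals

$$M_{s,\phi}(\vartheta)=D_s\,R_{(\phi-\vartheta)/2}\,D_{s'}^2\,R_{(\phi+\vartheta)/2}\,D_s.\tag{5.3}$$

With $B(\vartheta)=\sigma D_{s'}R_{(\phi+\vartheta)/2}D_s$, this gives the duality

$$B(\vartheta+2\pi\alpha)\,M_{s,\phi}(\vartheta)\,B(\vartheta)^{-1}=M_{s',\,-\phi-\pi\alpha}(\vartheta+\pi\alpha).\tag{5.4}$$

The matrix $B$ adds half a turn and then reverses the orientation. So it changes the label $k$ into $-k-1$.

**Lemma 3.** *The function $L$ has no positive local maximum on $\mathcal S$.*

*Proof.* Suppose that $M\in\mathcal S$ is such a point. Every nearby point of $\mathcal M$ is conjugate to a nearby point of $\mathcal S$. For $s\ne0$ this is the continuity in Lemma 2. For $s=0$ it follows from (5.2), after a conjugation by $\sigma$ if necessary. Thus $M$ is a local maximum of $L$ on $\mathcal M$.

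The cocycle $M$ is uniformly hyperbolic. Let $P(x)$ be the projection onto its unstable direction along the stable one, so that $P(x+\alpha)=MPM^{-1}$. Near $M$, the top Lyapunov exponent is a smooth function on the space $\mathcal X$ of all real matrix trigonometric polynomials of degree at most one. Its differential is $X\mapsto\int\operatorname{tr}(PM^{-1}X)\,dx$.

Apply the Lagrange multiplier rule to the constraints $\det M\equiv1$ and $\operatorname{tr}M_1=1$. It gives $c_0\in\mathbb R$, $c_1\in\mathbb C$ and a real scalar trigonometric polynomial $g$ of degree at most two, not all zero, such that

$$\int\operatorname{tr}(YX)\,dx=2\operatorname{Re}(c_1\operatorname{tr}X_1)\quad\text{for all }X\in\mathcal X,\qquad Y=(c_0P+g)M^{-1}.$$

Hence the Fourier coefficients of $Y$ satisfy $Y_0=0$ and $Y_1=\bar c_1\,\mathrm{Id}$. Write $Y=Y^++\overline{Y^+}$, where $Y^+=\sum_{j\ge1}Y_jz^j$.

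The matrix $(YM)(x+\alpha)-(MY)(x)=g(x+\alpha)-g(x)$ is scalar. It equals $\Delta+\overline\Delta$, where
$$\Delta=(Y^+M)(x+\alpha)-(MY^+)(x).$$
The constant term of $\Delta$ is the commutator $[Y_1,\overline{M_1}]=0$. So $\Delta$ contains only positive frequencies, and it is therefore scalar too.

It follows that the traceless part $Q$ of $Y^+M$ satisfies $Q(x+\alpha)=MQM^{-1}$. In the hyperbolic splitting, the off-diagonal entries of $Q$ vanish because $Q$ is bounded. The diagonal entries are invariant under $x\mapsto x+\alpha$. So $Q$ is a constant multiple of $P-\frac12$.

Suppose that $Q\ne0$. Then the real matrix $P$ has no negative frequencies, so it is constant. Thus $M$ is diagonal in a constant real basis. Its diagonal entries are real trigonometric polynomials with product $1$, hence constants. This contradicts $\operatorname{tr}M_1=1$.

Therefore $Q=0$, that is, $Y^+M=g^+$ is scalar. The identity $c_0P+g=g^++\overline{g^+}$ gives $c_0=0$. The constant term $\bar c_1\overline{M_1}$ of $Y^+M$ is scalar only if $c_1=0$. Then $g^+M^{-1}=Y^+=O(z^2)$ as $z\to0$. Since $M^{-1}$ has a pole at $0$, we get $g^+=O(z^3)$. As $g$ has degree at most two, $g=0$. All the multipliers vanish, which is a contradiction. ∎

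### 5.2. Proof of assertion (1)

The gaps of Harper's operator are disjoint, so their lengths tend to zero. The function $L$ is continuous and vanishes at their ends. Hence $h_k\to0$.

For $k\ne0$ and $|s|<1$, let $h_k(s)$ be the supremum of $L$ over the uniformly hyperbolic points of $\mathcal S$ with this value of $s$ and with label $k$. Put $h_k(s)=0$ if there are no such points.

The function $h_k(s)$ is continuous, and the supremum is attained when it is positive. Indeed, the function equal to $L$ at the points with label $k$ and to zero elsewhere is continuous on $\mathcal S$. The projection $(s,u,v)\mapsto s$ is open. Finally, for large $|u|$ the label is $0$, locally uniformly in $s$.

By Lemma 3, $h_k(s)$ has no positive local maximum. The conjugation by $\sigma$ and the duality (5.4) give

$$h_k(0)=h_{|k|},\qquad h_k(-s)=h_{-k}(s),\qquad h_k(s)=h_{-k-1}(s')\quad(0<s<1,\ k\neq0,-1).\tag{5.5}$$

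Define a function $h$ on $[1,\infty)$ by $h(k+s)=h_k(s)$ for $k\ge1$ and $0\le s<1$. By (5.5), $h_k(s)=h_{k+1}(-s')$, and $s'\to0$ as $s\to1$. So near the point $k+1$, the function $h$ is a reparametrization of $h_{k+1}(\cdot)$ near $0$. Thus $h$ is continuous and has no positive local maximum in $(1,\infty)$.

Suppose that $h(t_1)<h(t_2)$ for some $t_1<t_2$. Choose an integer $t_3>t_2$ with $h(t_3)<h(t_2)$. Then $h$ has a positive interior maximum on $[t_1,t_3]$, which is impossible. So $h$ is nonincreasing, and assertion (1) is proved.

Together with (5.5), this also gives

$$h_{|k|+1}\le h_k(s)\le h_{|k|-1}\qquad(|k|\ge2,\ |s|<1).\tag{5.6}$$

### 5.3. Reduction to the model equation

Let $\beta(\alpha)=0$, $A\in\mathcal G$ and $E_0\in\Sigma$. We start from (3.1).

For $E\in\Sigma\cap W$, the slope of $L(E,\cdot)$ is $2\pi$ both at $0+$ and at $\varepsilon_0$. By convexity and (3.2), $\operatorname{Re}\chi(E)=0$. Since $\Sigma$ has no isolated points and $\chi$ is analytic, $\operatorname{Re}\chi=0$ on all of $W\cap\mathbb R$.

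Because $\beta(\alpha)=0$, the equation $\varphi(\omega z)-\varphi(z)=\psi-\chi$ has a solution holomorphic in $W\times\Pi$, given by its Laurent series. After multiplying $F$ by $\operatorname{diag}(e^\varphi,e^{-\varphi})$ we have

$$F(\omega z)^{-1}A_E\,F(z)=\operatorname{diag}(e^{\chi}z^{-1},\,e^{-\chi}z).\tag{5.7}$$

The matrix $F^*(E,z)=\overline{F(\bar E,1/\bar z)}$ satisfies the reflected relation near the circle $|z|=e^{2\pi\varepsilon_0}$.

Use $F$ and $F^*$ as transition matrices of a rank two bundle $\mathcal V_E$ on the Riemann sphere. A section of $\mathcal V_E$ is a vector function $y$, holomorphic between the two circles, such that $F^{-1}y$ extends holomorphically to the inner disc and $(F^*)^{-1}y$ extends to the outer one. For real $E$, the space of sections is invariant under the reflection $y(z)\mapsto\overline{y(1/\bar z)}$.

By the Birkhoff–Grothendieck theorem, $\mathcal V_E\cong\mathcal O(j)\oplus\mathcal O(-j)$ for some $j\ge0$. By Grauert's semicontinuity and base change theorems [26], $j$ is constant outside a discrete subset of $W$. Outside that subset, the sections of $\mathcal V_E$ and of its twists have local bases holomorphic in $E$. We exclude the discrete subset and take $E$ real. Averaging with the reflection makes the sections used below real for real $x$.

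*The case $j=0$.* Let the columns of $B$ be a real basis of sections. Then $\det B$ is a nonzero constant, and $B=FB_0$, where $B_0$ is holomorphic and invertible in the inner disc. By (5.7), the matrix $M=B(\omega z)^{-1}A_EB(z)$ extends to the inner disc with a simple pole at $0$. The residue has trace $e^\chi$, which has modulus one. By reflection, $M$ is a real trigonometric polynomial of degree one. After a translation of $x$ it lies in $\mathcal M$.

*The case $j\ge1$.* Up to a constant factor, there is one section with a zero of order $j$ at $\infty$, and it has no other zeros. Multiply it by $z^{j/2}$ and call the result $y(x)$. We may take $y$ real on the real axis. Put

$$y_+(x)=A_E(x-\alpha)y(x-\alpha),\qquad y_-(x)=A_E(x)^{-1}y(x+\alpha).$$

By (5.7), $\det(y_+,y)$ extends holomorphically to $0<|z|<\infty$. It is $O(z^{j-1})$ at $0$ and $O(z^{1-j})$ at $\infty$. So it is a constant $c_0$, which vanishes if $j\ge2$.

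If $c_0=0$, then $y$ spans an invariant line. The corresponding multiplier is real on the real axis and has no zeros, so its winding number is zero. Then $L(E,\varepsilon)$ does not depend on $\varepsilon$, contrary to (3.2). Hence $j=1$ and $c_0\ne0$.

We also have $\det(y,y_-)=c_0$. Therefore $y_++y_-=wy$, where $w=\det(y_+,y_-)/c_0$. By (5.7), $w$ has at most simple poles at $0$ and $\infty$, so $w=w_1z+w_0+\bar w_1z^{-1}$. In the basis $B=(y_+,-y)$ the cocycle becomes
$$\begin{pmatrix}w&-1\\1&0\end{pmatrix}.$$
Its Lyapunov exponent equals $2\pi\varepsilon$ near $\varepsilon_0$, and has the asymptote $2\pi\varepsilon+\ln|w_1|$. By convexity $|w_1|=1$. After a translation of $x$ we are again in $\mathcal M$.

In both cases the resulting element of $\mathcal M$ is locally analytic in $E$. By (5.2), so is $s^2$. Hence $s$ either vanishes identically or has isolated zeros, which we also exclude. Lemma 2 now gives the following statement.

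*Every point of $\Sigma$ outside a countable set has a neighbourhood $I_1$ in which $A_E$ is conjugate, continuously in $E$ and up to a translation of $x$, to a continuous path in $\mathcal S$. This path lies either in Harper's line or in the region $s>0$.*

### 5.4. Proof of assertion (2)

Let $\nu$ denote the function $N$ for the model. Along the path we have $N=\pm\nu+\gamma_0$, with a fixed sign and a fixed $\gamma_0=k_0\alpha+l_0$. Put $m=|k_0|+1$.

Let $\gamma=k\alpha+l$ be interior to $N(I_1)$, with $|k|>m$. The corresponding value of $\nu$ is $\gamma'=k'\alpha+l'$, where $k'=\pm(k-k_0)$ and $|k'|\ge2$. Along the path, $\nu$ takes values on both sides of $\gamma'$. By assertion (1), it suffices to prove that

$$h_{|k'|+1}\le\ell_A(\gamma)\le h_{|k'|-1}.$$

A point of the path with $\nu=\gamma'$ and $L>0$ has label $k'$. So the upper bound follows from (5.6).

If the path lies in Harper's line, it runs through the whole gap with label $k'$, and $\ell_A(\gamma)=h_{|k'|}$.

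It remains to consider a path $(s(E),\phi(E))$ in $(0,1)\times\mathbb R$. We may assume that $h_{|k'|+1}>0$. By (5.3), for fixed $s$ the family $\phi\mapsto M_{s,\phi}$ belongs to $\mathcal G$. The same formula gives $M_{s,\phi+\pi}(\vartheta+\pi)=-M_{s,\phi}(\vartheta)$, so increasing $\phi$ by $\pi$ preserves $L$ and increases $\nu$ by $1$. Hence the maximum of $L$ on the interval $\{\phi:\nu(s,\phi)=\gamma'\}$ is $h_{k'}(s)$, which is positive by (5.6).

This maximum is attained at only one point. Indeed, $M_{s,\phi}$ is uniformly hyperbolic for all nonreal $\phi$, and $e^{i\phi}M_{s,\phi}$ is a polynomial in $\zeta=e^{i\phi}$. So $L+\ln|\zeta|$ is a subharmonic function of $\zeta\in\mathbb C$ of logarithmic growth. Its Riesz measure is carried by the unit circle and the origin. The function $\ln|e^{i\phi}-e^{it}|$ is strictly concave in $\phi$ away from its singularities, and therefore $L$ is strictly concave in each gap.

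Denote the maximum point by $\phi_*(s)$. It is locally bounded. Its graph is closed, because $\nu$, $L$ and $h_{k'}$ are continuous. So $\phi_*$ is continuous.

Since $\nu$ is nondecreasing in $\phi$ and takes values on both sides of $\gamma'$ along the path, the function $\phi(E)-\phi_*(s(E))$ changes sign on $I_1$. At a zero of this function,
$$N(E)=\gamma,\qquad L(E)=h_{k'}(s(E))\ge h_{|k'|+1}.$$
This proves assertion (2), and with it the lemma on gaps. ∎

## 6. Proof of the theorem

We prove assertion (2) separately for $\beta(\alpha)=0$ and for $\beta(\alpha)>0$, and then deduce assertion (1).

### 6.1. Comparison of two combs when $\beta(\alpha)=0$

Use the indices $1$ and $2$ for the objects attached to $A$ and $A'$. Subtracting the given element of $\Gamma$ from $N_2$ and $\Theta_2$ only increases $m$ in (2.2). So we may assume that this element is zero.

Up to a countable set, $Y$ is covered by countably many bounded open intervals on which (2.2) holds for both families with a common $m$. Fix one such interval $J$, and fix $0<\delta<1$.

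Call a point $\gamma=k\alpha+l\in J$ with $|k|>m$ *exceptional* if

$$h_{|k|-m}>(1+\delta)\,h_{|k|+m}.$$

For such a point put $r_\gamma=h_{|k|-m}/\delta$. Fix the residue of $|k|$ modulo $2m$. Since $h_k$ is nonincreasing, the numbers $r_\gamma$ for successive exceptional values of $|k|$ decrease at least by the factor $1+\delta$. Each value of $|k|$ gives a bounded number of points of $J$. Hence
$$\sum_{\gamma\text{ exceptional}} r_\gamma^{\,t}<\infty\quad\text{for every }t>0 .$$
Therefore the set $\mathcal Z_\delta$ of points lying in infinitely many of the intervals $(\gamma-r_\gamma,\gamma+r_\gamma)$ has dimension zero.

For $j\ge m$, let $X_j$ be the set of points of $J\setminus\Gamma$ that lie in none of these intervals with $|k|>j$. The sets $X_j$ cover $J\setminus(\Gamma\cup \mathcal Z_\delta)$. Fix $j$ and a point $\xi_0\in X_j$, and define

$$\Phi(\xi+iy)=\xi+i\bigl((1+\delta)y+\delta\operatorname{dist}(\xi,X_j)\bigr).$$

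This is a bi-Lipschitz homeomorphism of the plane which fixes the points of $X_j$. It is $K$-quasiconformal, with $K=1+O(\delta)$.

Take a half-disc $U_2$ and a rectangle $\mathcal R$ for the second family as in Lemma 1. Choose $\mathcal R$ so that its base lies in $J$ and contains no point $k\alpha+l$ with $|k|\le j$. Then take a half-disc $U_1$ centred at $E_1(\xi_0)$ so small that $\Theta_1$ is univalent in it, $\Theta_1(U_1)$ avoids the slits of the first family, and $\Phi(\Theta_1(U_1))\subset \mathcal R$.

We claim that $\Phi(\Theta_1(U_1))$ avoids the slits of the second family. Let $\gamma+iy\in\Theta_1(U_1)$, where $\gamma=k\alpha+l$. Then $\pi y>\ell_1(\gamma)$. If $\gamma$ is not exceptional, (2.2) gives

$$\pi(1+\delta)y>(1+\delta)h_{|k|+m}\ge h_{|k|-m}\ge\ell_2(\gamma).$$

If $\gamma$ is exceptional, then $\delta\operatorname{dist}(\gamma,X_j)\ge\delta r_\gamma\ge\ell_2(\gamma)$. This proves the claim.

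By Lemma 1, the map

$$G=\Theta_2^{-1}\circ\Phi\circ\Theta_1:\ U_1\to U_2$$

is therefore well defined, injective and $K$-quasiconformal. By the Riemann mapping theorem $G=G_1\circ G_0$, where $G_0$ is a $K$-quasiconformal homeomorphism of $U_1$ and $G_1:U_1\to U_2$ is univalent.

Let $\xi\in X_j$ be close to $\xi_0$. Then $\Phi(\xi)=\xi$, and $E_2(\xi)$ is the only point of $\overline{U_2}$ that $\Theta_2$ maps to $\xi$. Hence $G(E)\to E_2(\xi)$ as $E\to E_1(\xi)$. For any set $X$ of such points $\xi$, the theorems of Mori and Hamilton give

$$\dim E_1(X)\le K\dim G_0(E_1(X))\le K\dim E_2(X).\tag{6.1}$$

We next compare the scaling exponents at $e_1=E_1(\xi_0)$ and $e_2=E_2(\xi_0)$. Let $0<\kappa<a_1(e_1)$, and consider the curve
$$\Lambda_r=\{G(e_1+it):\ 0<t\le r\}.$$
It issues from $e_2$. By Mori's theorem for $G_0$ and the Schwarz lemma for $G_1$, it reaches the height $\rho=r^K/C$. By (4.4), the set $\Theta_2(\Lambda_r)=\Phi\Theta_1(e_1+i(0,r])$ has diameter $O(r^\kappa)$.

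Apply (3.3) to $\Theta_2$ in the half-disc of radius $2\rho$ about $e_2$, and to the part of $\Lambda_r$ between $e_2$ and its first point at distance $\rho$ from $e_2$. We obtain

$$\rho\,|\Theta_2'(e_2+i\rho)|\le Cr^\kappa\le C\rho^{\kappa/K}.$$

By (4.4), $a_2(e_2)\ge\kappa/K$. Hence

$$a_1(e_1)\le K\,a_2(e_2).\tag{6.2}$$

Let $\mathcal Z$ be the union of the sets $\mathcal Z_\delta$, over $\delta=\frac12,\frac13,\dots$ and over our countably many intervals $J$, together with the discarded countable set. Then $\dim \mathcal Z=0$. By (4.5), the corresponding energies of both families also form sets of dimension zero.

Outside $\mathcal Z$, countable stability of the dimension allows us to let $\delta\to0$ in (6.1) and (6.2). Both inequalities then hold with $K=1$. Interchanging the two families proves assertion (2) for $\beta(\alpha)=0$.

### 6.2. The case $\beta(\alpha)>0$

As in [7], we compare the cocycle with a periodic one at a complex energy. There are $\beta_0>0$ and infinitely many reduced fractions $p/q$ with $|\alpha-p/q|\le e^{-\beta_0q}$. We write $o_*$ for any quantity that is exponentially small in $q$ along this sequence.

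Let $E\in\Sigma_A$ satisfy $a_A(E)>0$. We show that $N(E)$ is a rational or a Liouville number.

Put $\eta=e^{-\beta_0q/4}$. By (4.1) and (4.4),

$$\Theta_{p/q}(E+i\eta)=N(E)+o_*.\tag{6.3}$$

Let $t(x)$ be the trace of $A^{(q)}_{E+i\eta}(x)$, formed with the frequency $p/q$. It has period $1/q$.

The diagonal form (3.1) at $(\alpha,E)$ persists at $(p/q,\ E\pm i\eta)$, and $\psi$ changes by $o_*$ in a slightly thinner annulus. Since $\psi$ is analytic, its sum along an orbit of length $q$ is $q\chi(E)+o_*$. Also $\operatorname{Re}\chi(E)=0$. So for some real $\varphi_q$,
$$t(x)=e^{-i\varphi_q}z^{-q}(1+o_*)\quad\text{on }\operatorname{Im}x=\varepsilon_0 .$$
By reflection, $t(x)=e^{i\varphi_q}z^{q}(1+o_*)$ on $\operatorname{Im}x=-\varepsilon_0$. We compute the negative Fourier coefficients of $t$ on the first line and the positive ones on the second. For real $x$ this gives

$$t(x)=t_0+2\cos(2\pi qx+\varphi_q)+o_*,\tag{6.4}$$

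where $t_0$ does not depend on $x$.

For real $x$ the periodic cocycle is uniformly hyperbolic. Write its expanding eigenvalue as $e^{-i\theta(x)}$, with $\theta$ continuous and $\operatorname{Im}\theta>0$. Then $t=2\cos\theta$. By the construction in §4, this eigenvalue has winding number zero, so $\theta$ has period $1/q$. The same construction gives

$$\pi nq\,\Theta_{p/q}(E+i\eta)\equiv n\int_{\mathbb T}\theta\,dx\pmod{2\pi}.\tag{6.5}$$

In particular $\int\operatorname{Im}\theta\,dx=o_*$, by (6.3).

This forces $t_0=o_*$. Indeed, put $d=\min(|t_0|,1)$, and suppose that $d$ is much larger than the error in (6.4). Then $\operatorname{dist}(t(x),[-2,2])\ge d/C$ on a set of measure at least $\sqrt d/C$. Hence $\int\operatorname{Im}\theta\,dx\ge d^{3/2}/C$.

Thus $\cos\theta=\cos u+o_*$, where $u=2\pi qx+\varphi_q$. By continuity, on each interval $j\pi\le u\le(j+1)\pi$ we have $\theta=\pm u+2\pi l+o_*$, with a fixed sign and a fixed integer $l$. Averaging over two consecutive intervals gives $\int\theta\,dx\in\frac\pi2\mathbb Z+o_*$. By (6.3) and (6.5),

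$$\operatorname{dist}\bigl(2nqN(E),\mathbb Z\bigr)=o_* .$$

So $N(E)$ is rational or Liouville. These numbers form a set of dimension zero, and $a_A(E_A(\xi))=0$ for all other $\xi$.

By (4.5), the energies with $a_A>0$ form a set of dimension zero. The energies with $a_A=0$ do too. This follows from the standard covering argument which shows that, for a finite measure, the points of lower local dimension at most $t$ form a set of dimension at most $t$.

Hence $\dim\Sigma_A=0$. The same conclusions hold for $A'$, and assertion (2) follows.

### 6.3. Proof of the first assertion of the theorem

The group $\Gamma$ is dense, so the countably many intervals $J_{A'}-\gamma$ cover $J_A$. Assertion (2) and inequality (4.5) then give
$$\dim\Sigma_A\le\dim\Sigma_{A'},\qquad f_A\le f_{A'} .$$
By symmetry these are equalities. It remains to take Harper's family as $A'$.

Now apply assertion (2) with Harper's family as both $A$ and $A'$. It shows that the measurable function $\xi\mapsto a(E(\xi))$ on $(0,1)$ is invariant almost everywhere under the rotation by $\alpha$. By ergodicity it is constant almost everywhere. By assertion (2), every $A\in\mathcal G$ has the same constant. Since $N$ maps $dN$ to Lebesgue measure, the theorem is proved. ∎

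We end with two remarks.

First, condition (3) only needs to be known along a convergent sequence of distinct energies and at its limit $E_0$. In that case the analytic function $\operatorname{Re}\chi$ in (3.2) vanishes identically on the real axis near $E_0$, and the criticality test gives (3) in a neighbourhood of $E_0$. So for any analytic one-frequency Jacobi operator with nonvanishing hopping, the set of critical energies of acceleration one is either discrete or has dimension exactly $\dim\Sigma_\alpha$.

Second, the theorem concerns Hausdorff dimensions. It makes no claim about box or packing dimensions, and it does not determine the value of $\dim\Sigma_\alpha$. It also excludes the region $\lambda_1+\lambda_3\ge1$ in (1.1), where different behaviour was found in [1]; see also [6].
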